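\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lmax}{\lambda_{\max}}

\begin{document}

\title[Linear spaces on random hypersurfaces]{On the density of rational lines and linear spaces on random hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost all hypersurfaces of degree $d\geq 4$ over $\Q$ satisfy the Hasse principle for linear spaces of any given dimension, whenever the variety of these linear spaces is Fano. For lines on cubic hypersurfaces we need eight variables, one more than the Fano condition. We also obtain the expected lower bound for the number of linear spaces of bounded height, and an asymptotic formula in a range extending well below the square-root barrier. The proof combines a variance estimate with quantitative non-divergence in the space of lattices.
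\end{abstract}

\maketitle

\section{Introduction}

Rational linear spaces on hypersurfaces have been studied ever since Brauer \cite{Bra} and Birch \cite{Bir} used them to solve equations in many variables. Their density has been investigated with the circle method, for instance by Brandes \cite{Brn} for general forms and by Parsell \cite{Par} for diagonal ones. For lines on a diagonal cubic hypersurface, the expected asymptotic formula was obtained in $21$ variables by Zhao \cite{Zha}, in $19$ by Yeon \cite{Yeo}, and in $18$ by Parsell and Yeon \cite{PY}. For an arbitrary smooth cubic hypersurface, Browning, Chan and Rome \cite{BCR} find a rational line in $23$ variables, improving on \cite{Woo,BDL}. As they point out, a conjecture of Colliot-Th\'el\`ene predicts the Hasse principle for lines as soon as there are $7$ variables.

Our subject is the conjectural range, for a typical hypersurface of any degree and for linear spaces of any dimension. Fix $d\geq3$, $m\geq2$ and $n$, and put
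\[
R_j=\binom{d+j-1}{d},\quad \kappa_j=\binom{d+j-1}{j},\quad R=R_m,\quad \kappa=\kappa_m,\quad \iota=n-\kappa .
\]
An \emph{$m$-space} is an $m$-dimensional vector subspace of $n$-space, so that $2$-spaces are projective lines. For a general form $F$ of degree $d$ in $n$ variables, the $m$-spaces on which $F$ vanishes make up a smooth variety, whose anticanonical class is $\iota$ times the Pl\"ucker class \cite{DM}. This variety is therefore Fano when $n>\kappa$. The square-root barrier of the circle method lies at $n=2\kappa$.

We identify a rational $m$-space with its lattice $L$ of integer points, and define its height by $H(L)=\det L$. Let $N_F(B)$ be the number of $L$ with $H(L)\leq B$ and $F|_L=0$. Let $V(A)$ be the set of forms of degree $d$ with integer coefficients in $[-A,A]$. By \emph{almost all} we mean a proportion of $V(A)$ tending to $1$ as $A\to\infty$. We assume throughout that one of the following holds:
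\begin{equation}\label{range}
\begin{aligned}
&\text{(i) } d\geq4 \text{ and } n>\kappa;\qquad \text{(ii) } d=3,\ m=2 \text{ and } n\geq8;\\
&\text{(iii) } d=3 \text{ and } n\geq\kappa+m/3+2 .
\end{aligned}
\end{equation}

\begin{theorem}\label{thm1}
Let $\xi=\xi(A)\to\infty$. For almost all $F\in V(A)$, if $F$ vanishes on an $m$-space over every completion of $\Q$, then it vanishes on a rational $m$-space of height at most $\xi A^{R/\iota}$. This remains true if at finitely many places $v$ the local and the rational $m$-spaces are required to lie in given open sets, semialgebraic for $v=\infty$ and compact otherwise.

The proportion of $F\in V(A)$ vanishing on a rational $m$-space tends to $\prod_v\delta_v>0$. Here $\delta_v$ is the probability that a form with coefficients uniformly distributed in $[-1,1]$, or in $\Z_p$, vanishes on an $m$-space over $\Q_v$.
\end{theorem}

To state the counting result, put
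\begin{gather*}
\gamma_e=\binom{e+m-1}{m}\Big/\left(\binom{e+n-1}{e}-\binom{e+m-1}{e}\right),\\
\gamma=\min_{\substack{e_1,e_2\geq1\\ e_1+e_2\leq d}}(\gamma_{e_1}+\gamma_{e_2}),\qquad
\tau=\max_{1\leq k\leq n-m}\left(\frac1k-\frac{n-m-k}{R_{m+k}-R}\right).
\end{gather*}
Section \ref{sec2} defines a constant $\mathfrak c>0$, the singular integral $\mathfrak J(F)$, and the product $\mathfrak S_P(F)$ of the $p$-adic densities over $p\leq P$.

\begin{theorem}\label{thm2}
Let $\beta<1/\gamma$, and let $B=B(A)\leq A^\beta$ satisfy $B^\iota/A^R\to\infty$. Let $\eps>0$, and let $P$ be sufficiently large in terms of $\eps$. Then, for large $A$, all but a proportion $\eps$ of the $F\in V(A)$ satisfy
\begin{equation}\label{lower}
N_F(B)\geq(1-\eps)\,\mathfrak c\,\mathfrak J(F)\mathfrak S_P(F)B^\iota .
\end{equation}
If also $\beta<1/\tau$, then \eqref{lower} may be replaced by
\begin{equation}\label{asym}
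\big|N_F(B)-\mathfrak c\,\mathfrak J(F)\mathfrak S_P(F)B^\iota\big|\leq\eps\,\mathfrak c\,\mathfrak J(F)\mathfrak S_P(F)B^\iota .
\end{equation}
If $R\tau<\iota$ and $\xi\to\infty$, then $N_F(A^{R/\iota}/\xi)=0$ for almost all $F$.
\end{theorem}

We shall see that $R\gamma<\iota$ and $\gamma,\tau\leq1/2$. Hence the range for \eqref{lower} is never empty, and that for \eqref{asym} is non-empty when $n>\kappa+R/2$. For lines the last condition reads $n>(d+1)^2/2$, whereas the square-root barrier is $d(d+1)$. In the cubic case we can say slightly more.

\begin{corollary}\label{cor}
Let $d=3$, $m=2$, $n\geq8$ and $\xi\to\infty$. Then \eqref{asym} holds, in the sense of Theorem \ref{thm2}, for $\xi A^{4/(n-6)}\leq B\leq A^{15/4}$. For almost all $F\in V(A)$ with a line over every completion, the least height of a rational line lies between $\xi^{-1}A^{4/(n-6)}$ and $\xi A^{4/(n-6)}$.
\end{corollary}

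These results are statistical, and say nothing about any particular hypersurface or about the thin family of diagonal ones. They leave open some cubic cases of small index; for lines, the only Fano case left open is $(d,n)=(3,7)$. We also do not replace $\mathfrak S_P(F)$ by the full Euler product.

The closest earlier work concerns points. The Hasse principle for almost all Fano hypersurfaces was conjectured by Poonen and Voloch \cite{PV}. It was proved by Browning, Le Boudec and Sawin \cite{BLS} apart from cubic surfaces, which were settled by Browning and Zanoli \cite{BZ}; see also \cite{LB,MS}. From \cite{BLS} we take the comparison in mean square with a localised counting function, and the use of products to construct small forms with prescribed zeros.

Linear spaces bring two new difficulties. First, their heights are as large as $A^R$, and the linear forms vanishing on one of them may all be too large to be of use. We show that the lattice of forms of each degree vanishing on a typical $L$ is nearly balanced, using the non-divergence theorem of Kleinbock and Margulis \cite{KM} and the FKG inequality \cite{FKG}. Products then give small forms vanishing on \emph{every} pair of such spaces. Discarding unbalanced lattices is in the spirit of Peyre's notion of freeness (see \cite{BHW}), and the reduction to invariant subspaces is in that of \cite{ABRS}. Secondly, two distinct linear spaces can meet, and such pairs need separate treatment.

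Implied constants may depend on $d,m,n$ and on the quantities $\beta,\eta,f$ fixed below. Limits are taken as $A\to\infty$ unless stated otherwise. We write $\lambda_1$ and $\lmax$ for the first and last successive minima of a lattice. Quotient lattices carry the metric given by orthogonal projection.

\section{Preliminary}\label{sec2}

In this section we fix notation, state three lemmas, and deduce the theorems from them.

Let $V^{(e)}$ be the lattice of integral forms of degree $e$, and put $V=V^{(d)}$. We use the norm $\|\sum c_\alpha x^\alpha\|^2=\sum c_\alpha^2\,\alpha!/e!$. It is invariant under the orthogonal group, and restriction to a subspace is an orthogonal projection. For a primitive lattice $L\subset\Z^n$, let $I_L^{(e)}\subset V^{(e)}$ consist of the forms vanishing on $L$. Put $I_L=I_L^{(d)}$ and $L^\perp=I_L^{(1)}$. Then $L^\perp$ is dual to $\Z^n/L$ and has determinant $H(L)$. If $L$ has rank $j$, then $V/I_L$ is the lattice of integral forms on $L$. It has rank $R_j$, and since $dR_j=j\kappa_j$ we have
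\begin{equation}\label{det}
\det V/\det I_L=b_jH(L)^{-\kappa_j}
\end{equation}
for a constant $b_j>0$.

Let $\PP$ be the probability measure on $V$ with weights proportional to $e^{-\pi\|F\|^2/A^2}$, and let $\EE$ denote expectation. The uniform measure on $V(A)$ is $O(\PP)$, so it suffices to bound exceptional sets with respect to $\PP$. If $\Lambda\subset V$ is a lattice of corank $c$, and $F_1,F_2,\dots\in\Lambda$ form a basis of $\Lambda\otimes\Q$, then Minkowski's second theorem gives
\begin{equation}\label{upper}
\PP(F\in\Lambda)\ll A^{-c}(\det\Lambda)^{-1}\prod_i\max(1,\|F_i\|/A).
\end{equation}
If $\lmax(\Lambda)=o(A)$, then comparison with a Riemann integral gives
\begin{equation}\label{equi}
\PP(F\in\Lambda)=(1+o(1))A^{-c}\det V/\det\Lambda .
\end{equation}
In this case, for fixed $q$ and conditionally on $F\in\Lambda$, the pair $(F/A,F\bmod q\Lambda)$ equidistributes for the product of the Gaussian measure on $\Lambda\otimes\R$ and the uniform measure on $\Lambda/q\Lambda$. This is uniform for bounded Lipschitz test functions.

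Let $G_v$ be the Grassmannian of $m$-spaces over $\Q_v$, with the probability measure $\mu_v$ invariant under $O(n)$ or $GL_n(\Z_p)$. Put $\cG=\prod_vG_v$ and $\mu=\prod_v\mu_v$. By Schmidt \cite{Sch} and Peyre \cite[Corollaire 6.2.17]{Pey}, there is a constant $c_0>0$ such that
\[
B^{-n}\sum_{H(L)\leq B}g(L)\to c_0\int g\,d\mu\qquad(B\to\infty)
\]
for every continuous $g$ on $\cG$. Define
\[
\mathfrak c=b_mc_0n/\iota,\qquad M=\mathfrak cB^\iota A^{-R},\qquad \omega(L)=b_mH(L)^{-\kappa}/(\mathfrak cB^\iota).
\]
Then partial summation gives
\begin{equation}\label{weights}
\sum_{H(L)\leq B}\omega(L)g(L)\to\int g\,d\mu .
\end{equation}

Fix $f=\prod_vf_v$ with $f_v:G_v\to[0,1]$. We suppose that $f_\infty$ is continuous and semialgebraic, that each $f_p$ is locally constant, and that $f_p=1$ for large $p$. For $0<t<1$ and $k\geq1$ put
\begin{gather*}
\psi_t(F,L)=(1-t)^{-R/2}\exp\Big(-\frac{\pi t}{1-t}\|F|_L\|^2\Big),\\
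\sigma_{\infty,t}(F)=\int f_\infty(L)\psi_t(F,L)\,d\mu_\infty(L),\qquad
\sigma_{p,k}(F)=p^{kR}\int_{F|_L\equiv0\ (p^k)}f_p\,d\mu_p .
\end{gather*}
The pairs $(F,L)$ with $F|_L=0$ form a vector bundle over the Grassmannian. By generic smoothness, there is a non-zero homogeneous polynomial $\cD$ such that the $R$ equations $F|_L=0$ have only non-singular solutions $L$ when $\cD(F)\neq0$. By the implicit function theorem, the limits $\sigma_\infty=\lim_{t\to1}\sigma_{\infty,t}$ and $\sigma_p=\lim_{k\to\infty}\sigma_{p,k}$ exist locally uniformly on $\{\cD\neq0\}$. On this set $\sigma_v$ is continuous, and $\sigma_v(F)>0$ exactly when $F$ vanishes on some $L\in G_v$ with $f_v(L)>0$. We put $\sigma_v=0$ where $\cD=0$, and note that $\PP(\cD(F)=0)\to0$. Define
\[
\Sigma_P(F)=\sigma_\infty(F/A)\prod_{p\leq P}\sigma_p(F).
\]
When $f=1$, put $\mathfrak J=\sigma_\infty$ and $\mathfrak S_P=\prod_{p\leq P}\sigma_p$. As $\sigma_\infty$ is homogeneous of degree $-R$, we then have $M\Sigma_P=\mathfrak c\,\mathfrak J\,\mathfrak S_PB^\iota$.

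Given $\beta<1/\gamma$, fix $\eta>0$ with $\beta(\gamma+2\eta)<1$. Put $X=B^{1/m}$ and $Y=B^{1/(n-m)}$. For $T\geq2$, let $\cR_T$ be the set of rational $m$-spaces $L$ such that
\begin{gather}
B/T\leq H(L)\leq B,\qquad\lambda_1(L)\geq X/T,\qquad\lambda_1(L^\perp)\geq Y/T,\label{R1}\\
\lmax(I_L^{(e)})\leq B^{\gamma_e+\eta}\qquad(1\leq e\leq d).\label{R2}
\end{gather}
We call these spaces \emph{regular}, and define
\[
Z_T(F)=M^{-1}\sum_{L\in\cR_T,\ F|_L=0}f(L).
\]

\begin{lemma}\label{local}
For every $\eps>0$ there is $\delta>0$ such that $\limsup\PP(0<\Sigma_P\leq\delta)\leq\eps$ for all large $P$. Moreover $\prod_v\delta_v>0$. If $f=1$, the proportion of $F\in V(A)$ with $\Sigma_P(F)>0$ tends to $\delta_\infty\prod_{p\leq P}\delta_p$.
\end{lemma}

\begin{lemma}\label{main}
Suppose that $M\to\infty$ and $B\leq A^\beta$ with $\beta<1/\gamma$. Let $\eps>0$. If $P$ is large in terms of $\eps$, and $T$ is large in terms of $\eps$ and $P$, then
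\[
\limsup\PP(|Z_T-\Sigma_P|>\eps)\leq\eps .
\]
\end{lemma}

\begin{lemma}\label{first}
Suppose that $B\leq A^\beta$ with $\beta<1/\tau$. For any set $\mathcal S$ of rational $m$-spaces of height at most $B$, one has
\[
M^{-1}\sum_{L\in\mathcal S}\PP(F\in I_L)\ll\sum_{L\in\mathcal S}\omega(L)+o(1).
\]
\end{lemma}

We shall also prove, in Lemma \ref{regular}, that
\begin{equation}\label{epsT}
\eps_T:=\limsup_{B\to\infty}\sum_{H(L)\leq B,\ L\notin\cR_T}\omega(L)\to0\qquad(T\to\infty).
\end{equation}

We now check the numerical claims of the introduction. We have
\[
\gamma_1=\frac1{n-m},\qquad\gamma_2=\frac{2(m+1)}{n^2+n-m^2-m},\qquad R=\frac{m\kappa}d,\qquad\kappa\geq\binom{m+2}2\geq3m .
\]
In case (i) of \eqref{range} we have $n>\kappa\geq\binom{m+3}3\geq m^2+m$, whence $R\gamma\leq2R\gamma_2\leq\kappa^2/n^2<1$. In case (ii) we have $\gamma\leq17/66$, whence $R\gamma<2\leq\iota$. In case (iii) we have
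\[
R\gamma\leq\frac{m(n-2)(n+3m+3)}{3(n^2+n-m^2-m)}<\frac m3+2\leq\iota .
\]
The strict inequality amounts to $6n^2+6n>3m^2n+m^3+m^2$, which holds because $2n>m^2+3m$. Thus $R\gamma<\iota$ in all cases.

Next, $\gamma\leq2/(n-m)<1/2$. The term $k=1$ in the definition of $\tau$ is at most $m/\kappa\leq1/3$, so $\tau\leq1/2$. In case (ii) the terms $k=1,2,3$ are at most $1/6$, $1/4$ and $22/93$, so $\tau\leq1/4$. Hence Corollary \ref{cor} follows from the two theorems.

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}]
Given $\eps$, take $\delta\leq1$ from Lemma \ref{local}, and apply Lemma \ref{main} with $\eps\delta$ in place of $\eps$. Outside a set of probability $O(\eps)$ we have $\cD(F)\neq0$, and either $\Sigma_P=0$, or else
\begin{equation}\label{dich}
\Sigma_P>\delta\qquad\text{and}\qquad|Z_T-\Sigma_P|\leq\eps\Sigma_P .
\end{equation}

Take $f=1$. If $\Sigma_P=0$ and $\cD(F)\neq0$, then $N_F(B)=0$. Since $N_F(B)\geq MZ_T$, we obtain \eqref{lower} after adjusting $\eps$. If $\beta<1/\tau$, then Lemma \ref{first} gives $\limsup\EE(N_F(B)/M-Z_T)\ll\eps_T$. On taking $T$ large, we obtain \eqref{asym} from \eqref{epsT} and Markov's inequality. If $R\tau<\iota$ and $B=A^{R/\iota}/\xi$, then Lemma \ref{first} gives $\EE N_F(B)\ll M\to0$. This proves Theorem \ref{thm2}.

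For Theorem \ref{thm1}, choose $\beta$ with $R/\iota<\beta<1/\gamma$, and put $B=\min(\xi A^{R/\iota},A^\beta)$. Choose $f_v$ to be positive exactly on the prescribed open set, with $f_v=1$ if none is prescribed. If $\cD(F)\neq0$ and $F$ satisfies the local hypothesis, then $\Sigma_P(F)>0$, and \eqref{dich} gives $Z_T(F)>0$. As $\eps$ is arbitrary, the first part follows. When $f=1$, the same argument shows that the set of forms with a rational $m$-space differs from $\{\Sigma_P>0\}$ by a proportion $O(\eps)$. The second part therefore follows from Lemma \ref{local}.
\end{proof}

Section \ref{sec3} shows that most spaces are regular, and Section \ref{sec4} studies pairs of regular spaces. Lemma \ref{main} is proved in Section \ref{sec5}, and Lemmas \ref{local} and \ref{first} in Section \ref{sec6}.

\section{Regular spaces}\label{sec3}

We begin with a standard count.

\begin{lemma}\label{count}
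Let $1\leq k<s$ and $y_1\geq\dots\geq y_k\geq1$. The number of primitive lattices of rank $k$ in $\Z^s$ whose successive minima, in decreasing order, lie in $[y_i,2y_i)$ is $O(\prod_iy_i^{s-k+2i-1})$. In particular, there are $O(B^s)$ primitive lattices of rank $k$ and determinant at most $B$, and $O(B^sQ^{-1/2})$ of them have $\lmax\geq Q\lambda_1$.
\end{lemma}

\begin{proof}
Such a lattice has a basis with $|v_i|\asymp y_i$. Adding to $v_i$ multiples of the $v_l$ with $l>i$ produces $\gg\prod_{i<l}y_i/y_l$ bases with $|v_i|\ll y_i$. There are $O(\prod y_i^s)$ such tuples in all, and this gives the first claim. The bound is at most $(\prod y_i)^sy_k/y_1$, and the other claims follow by dyadic summation.
\end{proof}

We use the following case of \cite[Theorem 5.2]{KM}. Let $\Phi:\R^s\to GL_N(\R)$ be a polynomial map, and let $\rho>0$. Suppose that $\sup_{u\in[0,1]^s}\|\Phi(u)\mathbf v\|\geq\rho$ whenever $\mathbf v$ is the exterior product of a basis of a non-zero primitive sublattice of $\Z^N$. Then
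\begin{equation}\label{KM}
\operatorname{meas}\{u\in[0,1]^s:\lambda_1(\Phi(u)\Z^N)<\epsilon\}\ll\epsilon^\alpha .
\end{equation}
Here $\alpha>0$ and the implied constant depend only on $s$, $N$, $\rho$ and $\deg\Phi$.

Fix $e$ with $1\leq e\leq d$. Write $z=(x_1,\dots,x_m)$ and $w=(x_{m+1},\dots,x_n)$. Let $J\subset V^{(e)}$ be the lattice of forms vanishing on $\{w=0\}$. For a real $m\times(n-m)$ matrix $u$, define operators on $J\otimes\R$ by
\[
\mathbf n(u)F=F(z-uw,w),\qquad\mathbf aF=B^{-\gamma_e}F(z/X,Yw),\qquad\Phi(u)=\mathbf a\,\mathbf n(u).
\]
The substitution $(z,w)\mapsto(z/X,Yw)$ has determinant $1$ on $V^{(e)}$, and determinant $B^{-\binom{e+m-1}m}$ on $V^{(e)}/J$. Hence $\det\Phi(u)=1$, by the definition of $\gamma_e$.

\begin{lemma}\label{nondiv}
There is $\alpha>0$ such that, uniformly for $B,Q\geq1$, the set of $u\in[0,1]^{m(n-m)}$ with $\lmax(\Phi(u)J)>Q$ has measure $O(Q^{-\alpha})$.
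\end{lemma}

\begin{proof}
By Minkowski's second theorem, it suffices to verify the hypothesis of \eqref{KM} with $\rho$ independent of $B$.

Write the monomials of $J$ as $x_{i_1}\cdots x_{i_e}$, where $i_1\leq\dots\leq i_e$ and $i_e>m$, and order them componentwise. They form a finite distributive lattice, on which the degree in $w$ is an increasing function. Each monomial is an eigenvector of $\mathbf a$. The logarithm of its eigenvalue is an increasing function of its degree in $w$, and has mean zero. The FKG inequality \cite{FKG} says that two increasing functions on a finite distributive lattice are non-negatively correlated for the uniform measure. So if $\mathbf v'$ is the exterior product of an upward closed set of monomials, then $\mathbf a$ multiplies $\mathbf v'$ by a factor at least $1$.

The group $\mathcal B$ of invertible upper triangular substitutions acts on $J\otimes\mathbb C$. A subspace fixed by $\mathcal B$ is spanned by monomials, since these have distinct weights. The set of these monomials is upward closed, since $x_i$ may be replaced by $x_i+x_{i+1}$. Let $\mathbf v$ be a non-zero real decomposable exterior product. By Borel's fixed point theorem, the closure of the $\mathcal B$-orbit of the corresponding subspace contains a fixed point. Hence, for some $\mathbf v'$ as above, the coefficient of $\mathbf v'$ in $\mathbf b\mathbf v$ does not vanish identically for $\mathbf b\in\mathcal B$.

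Let $\mathcal C\subset\mathcal B$ consist of the operators $\mathbf l\,\mathbf n(u)$, where $u\in[0,1]^{m(n-m)}$ and $\mathbf l$ runs over a fixed compact neighbourhood of the identity in the real block diagonal part of $\mathcal B$. This set is Zariski dense, so the coefficient is non-zero for some $\mathbf b\in\mathcal C$. By compactness of the real Grassmannian, we may choose $\mathbf v'$ and $\mathbf b\in\mathcal C$ so that it is $\gg\|\mathbf v\|$ in absolute value. Then $\|\mathbf a\mathbf b\mathbf v\|\gg\|\mathbf v\|$. As $\mathbf l$ is bounded and commutes with $\mathbf a$, we obtain $\|\Phi(u)\mathbf v\|\gg\|\mathbf v\|$. Finally, $\|\mathbf v\|\gg1$ when $\mathbf v$ is integral.
\end{proof}

The next lemma transfers this statement from real $u$ to rational spaces. The transfer works because there are as many rational spaces as there are cells on which $\Phi$ is essentially constant.

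\begin{lemma}\label{regular}
The relation \eqref{epsT} holds.
\end{lemma}

\begin{proof}
The spaces with $H(L)\leq B/T_1$ have total weight $O(T_1^{-\iota})$, and every other space has weight $O(T_1^\kappa B^{-n})$. So it suffices to show that the proportion of irregular spaces is small when $T$ is large and $B\to\infty$.

If $L$ fails \eqref{R1}, then either $H(L)\leq BT^{-1/2}$, or one of $L$ and $L^\perp$ has $\lmax/\lambda_1\gg T^{1/2}$. By Lemma \ref{count}, there are $O(B^nT^{-1/4})$ such $L$. It remains to show that, for fixed $T$ and $e$, only $o(B^n)$ spaces satisfy \eqref{R1} but fail \eqref{R2}.

Under \eqref{R1}, all minima of $L$ are $\asymp_TX$, and all minima of $\Z^n/L$ are $\asymp_T1/Y$. Take a reduced basis of $L$, and extend it by lifting a reduced basis of $\Z^n/L$. For a suitable choice of the lifts, these vectors are the columns of a matrix
\[
\mathsf g=\mathsf k\,\mathsf a\,\mathsf n(u)\in GL_n(\Z),\qquad
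\mathsf a=\begin{pmatrix}XI&0\\0&Y^{-1}I\end{pmatrix},\quad
\mathsf n(u)=\begin{pmatrix}I&u\\0&I\end{pmatrix}.
\]
Here $u\in[0,1)^{m(n-m)}$, and $\mathsf k$ lies in a compact subset of $GL_n(\R)$ depending only on $T$. We have $I_L^{(e)}=\{F\circ\mathsf g^{-1}:F\in J\}$, and so
\[
\lmax(I_L^{(e)})\asymp_TB^{\gamma_e}\lmax(\Phi(u)J).
\]

Divide the unit cube into equal cells of side $\asymp1/(XY)$. There are $\asymp(XY)^{m(n-m)}=B^n$ of them. If $u$ and $u'$ lie in the same cell, then
\[
\mathsf a\,\mathsf n(u')=\mathsf n(XY(u'-u))\,\mathsf a\,\mathsf n(u),
\]
and the first factor on the right is bounded. This has two consequences. First, if two spaces give points of the same cell, then the integral matrix $\mathsf g'\mathsf g^{-1}$ is bounded; hence each cell arises from $O_T(1)$ spaces. Secondly, if $L$ fails \eqref{R2}, then $\lmax(\Phi(u')J)\gg_TB^\eta$ throughout its cell. By Lemma \ref{nondiv} there are $O_T(B^{n-\alpha\eta})$ such cells.
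\end{proof}

\section{Pairs of spaces}\label{sec4}

Let $L\neq L'$ be rational $m$-spaces. Let $K=L\cap L'$ have rank $j<m$, and let $U$ be the saturation of $L+L'$. With the convention $H(0)=1$, put
\[
D=\frac{H(L)H(L')}{H(K)H(U)},\qquad
\Delta=\frac{\det I_L\det I_{L'}}{\det(I_L\cap I_{L'})\det I_K},\qquad\rho_j=\frac{R-R_j}{m-j}.
\]
Restriction to $L'$ maps $I_L$, with kernel $I_L\cap I_{L'}$, onto a sublattice of finite index in $I_K/I_{L'}$. Comparing determinants gives $\Delta=\prod_v\Delta_v$. Here $\Delta_p$ is the $p$-part of this index, and $\Delta_\infty^{-1}$ is the product of the non-zero singular values of the restriction map. The same argument for linear forms gives $D=\prod_vD_v$. All of these factors are at least $1$.

For $j=0$ these definitions make sense for any pair in $G_v^2$, if we assign the value $\infty$ to pairs that meet. In this way $\Delta$ becomes a function on $\cG^2$.

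Since $R_i-R_{i-1}=\kappa_{i-1}$, the number $\rho_j$ is the mean of $\kappa_j,\dots,\kappa_{m-1}$. We also note that the differences
\begin{equation}\label{diff}
\kappa_i-\kappa_{i-1}=\binom{d+i-2}i\geq i+1
\end{equation}
increase with $i$.

\begin{lemma}\label{DD}
One has $\Delta_p\leq D_p^{\rho_j}$ and $\Delta_\infty\ll D_\infty^{\rho_j}$. Moreover, $\rho_j\leq n-2m+j-1$.
\end{lemma}

\begin{proof}
Apply the elementary divisor theorem, or the singular value decomposition, to the restriction of $L^\perp$ to $L'$. We obtain integral, or orthonormal, coordinates $z_1,\dots,z_m$ on $L'$ and linear forms $\phi_{j+1},\dots,\phi_m$ vanishing on $L$. These forms are integral, or of norm $1$, and they satisfy
\[
\phi_i|_{L'}=s_iz_i,\qquad|s_{j+1}|_v\leq\dots\leq|s_m|_v,\qquad D_v=\prod_{i>j}|s_i|_v^{-1}.
\]
There are $\kappa_{i-1}$ monomials $z^\alpha$ of degree $d$ whose last variable is $z_i$. If $i>j$, then $s_iz^\alpha$ is the restriction of a multiple of $\phi_i$ which is integral, or of norm $O(1)$. Hence $\Delta_v\leq C_v\prod_{i>j}|s_i|_v^{-\kappa_{i-1}}$, with $C_p=1$ and $C_\infty\ll1$. The factors $|s_i|_v^{-1}$ decrease while the exponents increase. By Chebyshev's sum inequality we may therefore replace the exponents by their mean $\rho_j$.

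By \eqref{diff}, we have $\kappa-\kappa_{m-1}\geq m+1$, and $\kappa-\kappa_i\geq2m+1$ for $i\leq m-2$. So $\kappa-\rho_j\geq2m+1-m/(m-j)\geq2m-j$. The last claim follows since $\kappa\leq n-1$.
\end{proof}

\begin{lemma}\label{integral}
One has $\iint\Delta_p\,d\mu_p\,d\mu_p=1+O(p^{-2})$ and $\iint\Delta\,d\mu\,d\mu<\infty$.
\end{lemma}

\begin{proof}
Fix $L$. Over $\Z_p$, a random $L'$ is spanned by $m$ Haar-random vectors, conditioned to be independent modulo $p$. The probability of this condition is positive and is $1+O(p^{-2})$. The factor $D_p$ is the index, in its saturation, of the span of their images in $\Z_p^n/L\cong\Z_p^{n-m}$.

Without the conditioning, this index is distributed as a product of $m$ independent variables $|y|_p^{-1}$. Here $y$ is Haar-random in $\Z_p^k$, and $n-2m+1\leq k\leq n-m$. The moment of order $\rho_0$ of such a variable is $(1-p^{-k})/(1-p^{\rho_0-k})$. This is $1+O(p^{-2})$, because $k\geq\rho_0+2$. The first claim now follows from Lemma \ref{DD}.

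Over $\R$, span $L'$ by $m$ standard Gaussian vectors. The volume that they span is independent of $L'$. Dividing it by $D_\infty$ gives the volume spanned by their projections to $\R^n/L$. The latter is a product of independent chi variables with at least $n-2m+1>\rho_0$ degrees of freedom, so its moment of order $-\rho_0$ is finite. Hence $D_\infty^{\rho_0}$ is integrable, and the second claim follows.
\end{proof}

For the rest of this section we assume the hypotheses of Lemma \ref{main}. The spaces $L,L'$ are regular, and implied constants may depend on $T$. In particular, $\omega(L)\asymp B^{-n}$. Put
\[
h=H(K)/X^j,\qquad r=H(U)/Y^{n-2m+j},\qquad W=(XY)^{m-j}.
\]
As $K\subset L$ and $U^\perp\subset L^\perp$, we have $h,r\gg1$. Also,
\begin{equation}\label{hrD}
hrD\asymp W\qquad\text{and}\qquad W^{n-m}=X^{(m-j)n}.
\end{equation}

\begin{lemma}\label{pairs}
For given $L$ and $j$, the number of $L'$ for which $h$ and $r$ lie in given dyadic ranges is $O(h^mr^{n-2m+j}W^{m-j})$.
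\end{lemma}

\begin{proof}
The lattices $L/X$ and $Y(\Z^n/L)$ have all minima $\asymp1$. In them, $K$ and $U/L$ give primitive sublattices of determinants $h$ and $\asymp r$. By Lemma \ref{count}, there are $O(h^m)$ choices for $K$ and $O(r^{n-m})$ choices for $U$. Since $\lmax(U)\ll X$, the lattice $U$ contains $O(X^{2m-j}/H(U))=O(W/r)$ vectors of length $O(X)$. The space $L'$ is spanned by $K$ together with $m-j$ of these vectors.
\end{proof}

\begin{lemma}\label{joint}
If $j=0$, then uniformly in $L$ and $L'$ one has
\[
\PP(F\in I_L\cap I_{L'})=(1+o(1))M^2\omega(L)\omega(L')\Delta .
\]
If $1\leq j<m$, then
\[
\PP(F\in I_L\cap I_{L'})\ll M^2B^{-2n}A^{R_j}H(K)^{\kappa_j}D^{\rho_j}r^{\kappa_{j-1}}.
\]
\end{lemma}

\begin{proof}
Choose $e_1,e_2$ with $e_1+e_2\leq d$ and $\gamma=\gamma_{e_1}+\gamma_{e_2}$. By \eqref{R2}, there are short spanning sets for $I_L^{(e_1)}\otimes\Q$ and $I_{L'}^{(e_2)}\otimes\Q$. Multiply an element of the first by an element of the second and by a monomial of degree $d-e_1-e_2$. These \emph{short products} lie in $I_L\cap I_{L'}$ and have norm $O(B^{\gamma+2\eta})=o(A)$. They span the part $\mathcal J$ of degree $d$ of $\mathfrak a\mathfrak a'$, where $\mathfrak a$ and $\mathfrak a'$ are the ideals of $L$ and $L'$.

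Choose blocks of linear coordinates $y,z,z',w$ with $\mathfrak a=(z',w)$ and $\mathfrak a'=(z,w)$. Thus $y$ gives coordinates on $K$, and $w$ spans $U^\perp\otimes\Q$. Then
\[
\mathfrak a\cap\mathfrak a'=(w,zz'),\qquad\mathfrak a\mathfrak a'=(zz',zw,z'w,w^2).
\]
So $(I_L\cap I_{L'})\otimes\Q$ has, modulo $\mathcal J$, a basis consisting of the products of one $w$-coordinate with a monomial of degree $d-1$ in $y$.

If $j=0$ there are no such products, and $\lmax(I_L\cap I_{L'})=o(A)$. The first claim follows from \eqref{equi} and \eqref{det}.

Suppose that $j\geq1$. Let $\phi_1,\dots,\phi_{n-2m+j}$ attain the minima of $U^\perp$. Then $\|\phi_i\|\gg Y$ and $\prod_i(\|\phi_i\|/Y)\asymp r$. Since $\lambda_1(K)\gg X$, the dual of $K$ has a basis of vectors of length $O(1/X)$. The $\kappa_{j-1}$ monomials of degree $d-1$ in this basis lift to forms $g_l\in V^{(d-1)}$. The products $\phi_ig_l$ are a basis modulo $\mathcal J$.

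Each $g_l$ differs from a real form of norm $O(X^{1-d})$ by a real form vanishing on $K$. The product of the latter with $\phi_i$ lies in $\mathcal J\otimes\R$, since $\mathfrak a+\mathfrak a'$ is the ideal of $K$. We may therefore subtract from $\phi_ig_l$ an integral combination of short products, and obtain a form of norm
\[
\ll\|\phi_i\|X^{1-d}+A\ll A\|\phi_i\|/Y .
\]
With these forms and the short products, the product in \eqref{upper} is $O(r^{\kappa_{j-1}})$. The lattice $I_L\cap I_{L'}$ has corank $2R-R_j$. By \eqref{det} and Lemma \ref{DD}, the reciprocal of its determinant is $O(B^{-2\kappa}H(K)^{\kappa_j}D^{\rho_j})$. This gives the second claim.
\end{proof}

\begin{lemma}\label{meet}
The sum of $\PP(F\in I_L\cap I_{L'})$ over all regular pairs with $1\leq j<m$ is $o(M^2)$.
\end{lemma}

\begin{proof}
Put $l=m-j$. Since $M\to\infty$, we have $A\ll X^{d\iota/\kappa}$, and hence $A^{R_j}X^{j\kappa_j}\ll X^{jn\kappa_j/\kappa}$. There are $O(B^n)$ choices for $L$. By Lemmas \ref{pairs} and \ref{joint}, given dyadic ranges for $h$ and $r$ contribute $O(M^2)$ times
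\begin{equation}\label{dy}
B^{-n}X^{jn\kappa_j/\kappa}\,h^{m+\kappa_j}D^{\rho_j}r^{n-2m+j+\kappa_{j-1}}W^l .
\end{equation}

We claim that the exponent of $r$ is the largest of those of $h$, $D$ and $r$. For $D$ this follows from Lemma \ref{DD}. For $h$, note that \eqref{diff} gives $\kappa-\kappa_j\geq j+2+3(l-1)$, and so
\[
m+\kappa_j-(n-2m+j)\leq2j+3l-1-(\kappa-\kappa_j)\leq j\leq\kappa_{j-1}.
\]
It follows from \eqref{hrD} that \eqref{dy} is
\[
\ll B^{-n}X^{jn\kappa_j/\kappa}W^{n-m+\kappa_{j-1}}=X^{n\theta},\qquad
\theta=\frac{l\kappa_{j-1}}{n-m}-\frac{j(\kappa-\kappa_j)}\kappa .
\]
Now $n-m>\kappa/2$, while
\[
j(\kappa-\kappa_j)\geq jl(\kappa_{j+1}-\kappa_j)=l\kappa_{j-1}\frac{(d-1)(d+j-1)}{j+1}\geq2l\kappa_{j-1}.
\]
Hence $\theta<0$. There are only $O((\log B)^2)$ dyadic ranges, and the lemma follows.
\end{proof}

\section{Proof of Lemma \ref{main}}\label{sec5}

For a function $\Psi$ on $\cG^2$, write $\langle\Psi\rangle=\iint f(L)f(L')\Psi(L,L')\,d\mu\,d\mu$. Let $\Pi_L$ be the orthogonal projection of $V\otimes\R$ with kernel $I_L\otimes\R$. For $0\leq s<1$ and $q\geq1$, put
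\[
\Delta_{s,q}(L,L')=\det(1-s\Pi_{L'}\Pi_L\Pi_{L'})^{-1/2}\,[V:I_L+I_{L'}+qV],
\]
where the index is computed locally at the primes dividing $q$. This function is continuous on $\cG^2$. It increases to $\Delta$ as $s\to1$ and $q$ becomes divisible by every integer.

Take $P$ so large that $f_p=1$ for $p>P$. Let $q=\prod_{p\leq P}p^k$, and put
\[
S(F)=\sigma_{\infty,t}(F/A)\prod_{p\leq P}\sigma_{p,k}(F).
\]
We estimate the three terms of $\EE(Z_T-S)^2$, with $t$, $q$ and $T$ fixed.

First we show that
\begin{equation}\label{ZZ}
\limsup\EE Z_T^2\leq\langle\Delta\rangle .
\end{equation}
For regular $L$ we have $\lmax(I_L)=o(A)$, so \eqref{equi} gives
\begin{equation}\label{single}
\PP(F\in I_L)=(1+o(1))M\omega(L).
\end{equation}
Hence the pairs with $L=L'$ contribute $O(1/M)=o(1)$. By Lemma \ref{meet}, the pairs with $1\leq j<m$ contribute $o(1)$. By Lemma \ref{joint}, the remaining pairs contribute
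\[
(1+o(1))\sum_{L\cap L'=0}f(L)f(L')\omega(L)\omega(L')\Delta(L,L').
\]

When $j=0$ we have $h=1$ and $r\asymp_TW/D$. So Lemma \ref{pairs} gives $O_T(B^nD^{2m-n})$ spaces $L'$ for each $L$ and each dyadic range of $D$. By Lemma \ref{DD} we have $\Delta\ll D^{n-2m-1}$. Therefore the pairs with $D>Q$ contribute $O_T(1/Q)$.

For pairs with $D\leq Q$, we have $\Delta_\infty\leq C_Q$ and $\prod_p\Delta_p\leq C_Q$ for some integer $C_Q$. On these pairs $\Delta$ therefore equals
\[
\min(\Delta_\infty,C_Q)\,[V:I_L+I_{L'}+C_Q!\,V].
\]
This function is continuous on $\cG^2$ and is everywhere at most $\Delta$. By \eqref{weights}, these pairs contribute at most $\langle\Delta\rangle+o(1)$. Letting $Q\to\infty$ proves \eqref{ZZ}.

For the other two terms we use two identities. For $0\leq s\leq1$, let $\nu_{s,L}$ be the centred Gaussian measure on $V\otimes\R$ with covariance $(1-s\Pi_L)/2\pi$. Then $\nu_{0,L}=\nu_0$ is the limiting law of $F/A$, and $\nu_{1,L}$ is its limiting law conditionally on $F\in I_L$. Also $\nu_{t,L}=\psi_t(\cdot,L)\nu_0$. Under $\nu_{s,L}$, the vector $\Pi_{L'}F$ has covariance $(1-s\Pi_{L'}\Pi_L\Pi_{L'})/2\pi$ on the image of $\Pi_{L'}$. Evaluating a Gaussian integral, we obtain
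\[
\int\psi_t(F,L')\,d\nu_{s,L}(F)=\det(1-st\,\Pi_{L'}\Pi_L\Pi_{L'})^{-1/2}.
\]
Similarly, if $F$ is uniformly distributed in $I_L/qI_L$, then $q^R$ times the probability that $F|_{L'}\equiv0\pmod q$ is $[V:I_L+I_{L'}+qV]$.

Combine these identities with the equidistribution statement following \eqref{equi}. Taking $s=t$, we find that $\EE S^2\to\langle\Delta_{t^2,q}\rangle$. Taking $s=1$, we find that
\[
\EE(S\mid F\in I_L)=\int f(L')\Delta_{t,q}(L,L')\,d\mu(L')+o(1),
\]
uniformly for regular $L$. Hence \eqref{single}, \eqref{weights} and \eqref{epsT} give
\[
\liminf\EE(Z_TS)\geq\langle\Delta_{t,q}\rangle-O_{t,q}(\eps_T).
\]
Since $\Delta_{t^2,q}\leq\Delta_{t,q}$, we conclude that
\begin{equation}\label{var}
\limsup\EE(Z_T-S)^2\leq\langle\Delta-\Delta_{t,q}\rangle+O_{t,q}(\eps_T).
\end{equation}

By Lemma \ref{integral} and monotone convergence, the first term on the right is at most $\eps^3/16$ once $P$, $k$ and $1/(1-t)$ are all large in terms of $\eps$. Fix such a $P$. The point $(F/A,F)$ equidistributes in $(V\otimes\R)\times\prod_{p\leq P}(V\otimes\Z_p)$. In this space $S\to\Sigma_P$ locally uniformly, outside a closed null set, as $t\to1$ and $k\to\infty$. So we may choose $t$ and $k$ such that, in addition,
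\[
\limsup\PP(|S-\Sigma_P|>\eps/2)\leq\eps/2 .
\]
Finally, for large $T$ the second term in \eqref{var} is at most $\eps^3/16$. Chebyshev's inequality then gives $\limsup\PP(|Z_T-S|>\eps/2)\leq\eps/2$. This proves Lemma \ref{main}.\qed

\section{Proofs of Lemmas \ref{local} and \ref{first}}\label{sec6}

\begin{proof}[Proof of Lemma \ref{local}]
Suppose that $f_p=1$. On $V\otimes\Z_p$ the functions $\sigma_{p,k}$ form a martingale with mean $1$. By the congruence identity of Section \ref{sec5}, their second moments are at most $\iint\Delta_p$. So they converge in $L^2$, and Lemma \ref{integral} gives
\[
\int\sigma_p=1,\qquad\int\sigma_p^2=1+O(p^{-2}).
\]
By the Cauchy--Schwarz inequality, $\delta_p\geq1/\int\sigma_p^2$. Hence $\prod_p\delta_p>0$.

In particular, the variety of pairs $(F,L)$ with $F|_L=0$ dominates the space of forms. Its real points are Zariski dense, so one of them has $\cD(F)\neq0$. When $f=1$, the set $\{\sigma_\infty>0\}$ is therefore a non-empty open cone, and $\delta_\infty>0$.

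Let $\nu$ be the product of $\nu_0$ and the Haar measures on the $V\otimes\Z_p$. Regard $\Sigma_P$ as the function $\sigma_\infty\prod_{p\leq P}\sigma_p$ on this space. If $P_1$ is large and $P\geq P_1$, then $\prod_{P_1<p\leq P}\sigma_p$ has mean $1$ and variance $O(1/P_1)$. Hence
\[
\nu(0<\Sigma_P\leq\delta)\leq\nu(0<\Sigma_{P_1}\leq2\delta)+O(1/P_1).
\]
This is at most $\eps$ if we first take $P_1$ large and then $\delta$ small.

The set $\{\sigma_\infty>0\}$ is semialgebraic, and each set $\{\sigma_p>0\}$ is open and closed in $\{\cD\neq0\}$. So $\{\Sigma_P>0\}$ has a null boundary, and $\{0<\Sigma_P\leq\delta\}$ differs from its closure by a null set. The remaining claims follow from the equidistribution of $(F/A,F)$, for $\PP$ and for the uniform measure on $V(A)$ respectively.
\end{proof}

\begin{proof}[Proof of Lemma \ref{first}]
Let $\phi_1,\dots,\phi_{n-m}$ attain the minima of $L^\perp$ in decreasing order. Suppose that $y_i\leq\|\phi_i\|<2y_i$, with $y_i$ a power of $2$. The products of monomials with the $\phi_l$ for $l\geq i$ have norm $O(y_i)$. They span a subspace of codimension $R_{m+i-1}-R$ in $I_L\otimes\Q$. Hence \eqref{upper} gives
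\[
\PP(F\in I_L)\ll M\omega(L)\prod_i\max(1,y_i/A)^{\kappa_{m+i-1}}.
\]
This is satisfactory when $y_1\leq A$.

Suppose instead that exactly $k\geq1$ of the $y_i$ exceed $A$. Put $E=R_{m+k}-R$ and $\Theta=y_1\cdots y_k$, so that $A^k\leq\Theta\ll B$. Apply Lemma \ref{count} to $L^\perp$. The spaces with given $y_i$ contribute $O(M)$ times
\[
B^{-\iota}A^{-E}\prod_{i\leq k}y_i^{m+2i-1-\kappa+\kappa_{m+i-1}}\prod_{i>k}y_i^{m+2i-1-\kappa}.
\]
In each of the two products the exponents increase and the $y_i$ decrease. By Chebyshev's sum inequality, we may replace the exponents by their means, which are $m+k-\kappa+E/k$ and $\iota+k$. As $\prod_{i>k}y_i\ll B/\Theta$, the expression is
\[
\ll B^k\Theta^{m-n}(\Theta/A^k)^{E/k}.
\]
This bound is monotonic in $\Theta$. At $\Theta=A^k$ it equals $(B/A^{n-m})^k$, and at $\Theta=B$ it is at most $(B^\tau/A)^E$. Since $\tau\geq1/(n-m)$ and $\beta\tau<1$, both are bounded by a fixed negative power of $A$. There are $(\log A)^{O(1)}$ choices for the $y_i$, so these spaces contribute $o(M)$ in total.
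\end{proof}

\end{document}
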